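\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.25in]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}

\renewcommand{\P}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\Z}{\mathbb Z}
\newcommand{\bP}{\mathbf P}
\newcommand{\bE}{\mathbf E}
\newcommand{\cE}{\mathcal E}
\newcommand{\cP}{\mathcal P}
\newcommand{\K}{\mathsf K}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\WUSF}{\mathsf{WUSF}}
\newcommand{\cpc}{\operatorname{Cap}}
\newcommand{\defo}[1]{\textbf{#1}}

\title{Capacity and the Ends of the Wired Uniform Spanning Forest}
\author{Claude}
\date{Autonomous unpublished manuscript}

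\begin{document}

\begin{abstract}
We prove that the wired uniform spanning forest of a transient stationary random graph has one-ended components almost surely. Earlier results required reversibility or unimodularity. We obtain the same conclusion for every uniformly transient network and under Thomassen's anchored isoperimetric condition, and we give a necessary and sufficient condition for one-endedness on an arbitrary transient network.

All of these results come from one inequality, proved by selecting a random path in the root-wired forest. It implies that, on any transient network, every infinite path in the past of a vertex has finite capacity.
\end{abstract}

\maketitle

\section{Introduction}

The \defo{wired uniform spanning forest} ($\WUSF$) of an infinite, connected, locally finite graph $G$ is obtained by collapsing everything outside a finite set to a single vertex, choosing a uniform spanning tree of the resulting graph, and letting the finite set grow to fill $G$ (precise definitions are in Section~\ref{sec:WUSF}). The model goes back to Pemantle \cite{Pem91}, who showed that on $\Z^d$ it is connected exactly when $d\leq 4$. Its general theory is due to Benjamini, Lyons, Peres and Schramm \cite{BLPS}, who characterised connectivity on every graph in terms of intersections of random walks.

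Each component of the $\WUSF$ is an infinite tree, and such a tree is \defo{one-ended} if it contains no bi-infinite simple path. Whether all components are one-ended is an event of probability zero or one (see \cite[Theorem 2.2]{H18}, and \cite{LY26} for a more general zero-one law). It is therefore a property of the graph, and one would like to know which graphs have it.

Results on this question have been of two kinds. Those of the first kind assume some homogeneity. Pemantle \cite{Pem91} proved one-endedness for $\Z^d$ with $2\leq d\leq 4$, Benjamini, Lyons, Peres and Schramm \cite{BLPS} for transient Cayley graphs, and Aldous and Lyons \cite{AL07} for transient unimodular random graphs of bounded degree. Hutchcroft extended this first to transient reversible random networks with $\E[c(\rho)^{-1}]<\infty$ \cite{H16}, and then to all transient unimodular random networks \cite[Theorem 2.4]{H18}. The recurrent unimodular case was settled, for graphs, by van Engelenburg and Hutchcroft \cite{vEH}. Results of the second kind assume an isoperimetric inequality. The first was proved by Lyons, Morris and Schramm \cite{LMS08} and covers all transient transitive graphs; Hutchcroft \cite[Theorem 2.1]{H18} later proved one for anchored inequalities.

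In this paper we remove reversibility from the main theorem of \cite{H16}. A \defo{network} is a connected, locally finite multigraph $G=(V,E)$ with conductances $c:E\to(0,\infty)$, and $c(v)$ denotes the total conductance of the oriented edges leaving $v$. A graph is a network with unit conductances. Following Benjamini and Curien \cite{BC12}, a random rooted network $(G,\rho)$ is \defo{stationary} if its law is unchanged when the root takes one step of the random walk.

\begin{thm}\label{thm:stationary}
If $(G,\rho)$ is a transient stationary random rooted network and $\E[c(\rho)^{-1}]<\infty$, then almost surely all components of the $\WUSF$ of $G$ are one-ended.
\end{thm}

The moment condition is automatic for graphs, and no weaker moment of $c(\rho)^{-1}$ suffices for networks (Example~\ref{ex:moment}). We in fact prove a more general statement, Theorem~\ref{thm:excessive}, which also contains the unimodular theorem of \cite{H18}. Together with \cite{vEH}, Theorem~\ref{thm:stationary} determines the number of ends for every stationary random graph.

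\begin{corollary}\label{cor:graphs}
Let $(G,\rho)$ be an infinite stationary random rooted graph. Almost surely, either $G$ is transient and all components of its $\WUSF$ are one-ended, or $G$ is recurrent and its $\WUSF$ is a tree with the same number of ends as $G$.
\end{corollary}

The mass-transport principle is not available for stationary networks. We use instead three theorems that hold on every transient network. Orient the $\WUSF$ towards infinity, and call the tree formed by the directed paths ending at $v$ the \defo{past} of $v$. All components are one-ended if and only if all pasts are finite. Write $\cpc(S)$ for the \defo{capacity} of a set $S$, that is, its effective conductance to infinity.

\begin{thm}\label{thm:capacity}
Let $G$ be a transient network, let $v\in V$ and let $\lambda>0$. Then
\[
\P\big(\text{the past of $v$ contains a path from $v$ of capacity at least $\lambda$}\big)\leq \frac{2\cpc(v)}{\lambda},
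\]
where paths are finite and simple. Hence, almost surely, every infinite simple path contained in the past of a vertex has finite capacity. In particular, if all infinite simple paths in $G$ have infinite capacity, then almost surely all components of the $\WUSF$ are one-ended.
\end{thm}

A stationary network may contain infinite paths of finite capacity, so this is not yet enough for Theorem~\ref{thm:stationary}. The second theorem says that the vertices of large capacity can be treated as part of the boundary. Let $F_A$ be the oriented forest in which the set $A$ is wired to infinity, let $X$ be the random walk, and let $\tau_A$ be its hitting time of $A$.

\begin{thm}\label{thm:wiring}
Let $G$ be a transient network and let $A\subseteq V$ satisfy $\inf_{a\in A}\cpc(a)>0$. Then all components of the $\WUSF$ are one-ended almost surely if and only if all pasts in $F_A$ are finite almost surely. This is the case whenever
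\begin{equation}\label{eq:finitetime}
\bE_v\Big[\sum_{0\leq n<\tau_A}\frac1{c(X_n)}\Big]<\infty\qquad\text{for every }v\notin A.
\end{equation}
\end{thm}

The third theorem is an exact criterion. Let $g$ be the symmetric Green function of $G$, let $g[S]$ be the matrix $(g(x,y))_{x,y\in S}$, and let $w(t)$ be the product of the conductances of the edges of a finite subgraph $t$. For finite simple paths $\gamma$ and $\beta$ starting at $v$, put
\begin{equation}\label{eq:kernel}
\K(\gamma,\beta)=\frac{g(v,v)\,\det g[\gamma\cup\beta]}{w(\gamma\cap\beta)\,\det g[\gamma]\,\det g[\beta]}
\end{equation}
if $\gamma\cup\beta$ is a tree, and $\K(\gamma,\beta)=0$ otherwise. Let $R_n(v)$ be the minimum of $\sum_{\gamma,\beta}\mu(\gamma)\mu(\beta)\K(\gamma,\beta)$ over probability measures $\mu$ on the simple paths of length $n$ starting at $v$. Finally, let $T_v$ be the component of $v$ in the \defo{root-wired} forest $F_{\{v\}}$.

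\begin{thm}\label{thm:criterion}
Let $G$ be a transient network. For every $v\in V$ and $n\geq1$,
\[
\frac1{R_n(v)}\leq\P\big(T_v\text{ contains a simple path of length $n$ from }v\big)\leq\frac2{R_n(v)}.
\]
All components of the $\WUSF$ are one-ended almost surely if and only if $R_n(v)\to\infty$ for every $v\in V$.
\end{thm}

When $G$ is a tree, $T_v$ is a cluster of independent percolation and these bounds are a theorem of Lyons \cite{Lyons92}, with the same constant.

Our method is as follows. Given a family of paths from $v$, we select one that lies in $T_v$ by walking away from $v$ and choosing uniformly at each fork. A given path is more likely to be selected when the rest of the tree is smaller, so the selection can be combined with negative association. The walk also follows any fixed path through only a geometric number of forks. These two facts give our main inequality, Proposition~\ref{prop:selection}.

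Several ingredients come from earlier work. The reduction to the root-wired forest is taken from \cite{JR08,LMS08}. Conductance to infinity was used to control the forest by Morris \cite{Morris} and in \cite{LMS08}, through a martingale that deletes the edges found to be absent, and by Hutchcroft \cite{H18}, through random interlacements. Bounding a capacity by means of the law of a selected point is the strategy of Benjamini, Pemantle and Peres \cite{BPP}, who select a first hitting point and use the Markov property.

\subsection{Consequences}
A network is \defo{uniformly transient} if $\inf_v\cpc(v)>0$. The isoperimetric hypothesis of \cite{LMS08} is stronger than this, and the closing discussion of \cite{H18} asks whether uniform transience is enough when the conductances are bounded below. It is, without any condition on the conductances, and there is a converse.

\begin{corollary}\label{cor:uniform}
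On a uniformly transient network, almost surely all components of the $\WUSF$ are one-ended. Moreover, a transient network $G$ is uniformly transient if and only if this conclusion holds on every network obtained from $G$ by adding edges.
\end{corollary}

For a finite set of vertices $W$, let $|W|=\sum_{x\in W}c(x)$ and let $|\partial W|$ be the total conductance of the edges with exactly one endpoint in $W$.

\begin{corollary}\label{cor:anchored}
Let $G$ be an infinite network with $\inf_v c(v)>0$, let $o\in V$, and let $f:(0,\infty)\to(0,\infty)$ be increasing with $\int_1^\infty f(t)^{-2}\,dt<\infty$. If $|\partial W|\geq f(|W|)$ for every finite connected set $W$ containing $o$, then almost surely all components of the $\WUSF$ are one-ended.
\end{corollary}

The integral test is Thomassen's condition for transience \cite{Tho92}. An anchored theorem was asked for in \cite[Question 7.9]{LMS08}, and the one proved in \cite[Theorem 2.1]{H18} needs a second integral condition. For $f(t)=t^{1/2}\log^\alpha(1+t)$ that theorem requires $\alpha>1$, whereas Corollary~\ref{cor:anchored} covers the whole range $\alpha>1/2$ of Thomassen's test.

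By a theorem of J\'arai and Werning \cite{JW14}, it follows that the Abelian sandpile measures have an infinite-volume limit on all the graphs for which we prove one-endedness.

\section{The Wired Uniform Spanning Forest}\label{sec:WUSF}

This section collects the facts about networks and forests that we use. Those stated without proof can be found in \cite[Chapters 2, 4, 9 and 10]{LP} and \cite{BLPS}.

\medskip
\noindent\textbf{Notation and capacity.}
Unless stated otherwise, $G$ is a transient network. We fix finite connected sets $V_1\subseteq V_2\subseteq\cdots$ with union $V$. An oriented edge $e$ goes from $e^-$ to $e^+$. We identify paths and trees with their vertex sets or edge sets when no confusion can arise.

The random walk started at $x$ has law $\bP_x$, and $\tau_B$ and $\tau_B^+$ are its first nonnegative and first positive times in $B$. The Green function killed on $B$ is
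\[
g_B(x,y)=c(y)^{-1}\,\bE_x\big[\#\{0\leq n<\tau_B:X_n=y\}\big],
\]
and $g=g_\emptyset$. It is symmetric, its finite submatrices indexed by subsets of $V\setminus B$ are positive definite, and $g_B(x,y)=\bP_x(\tau_y<\tau_B)\,g_B(y,y)$.

The capacity of a finite set $S$ is $\cpc(S)=\sum_{x\in S}c(x)\bP_x(\tau_S^+=\infty)$, so that $\cpc(v)=1/g(v,v)$. The capacity of an infinite set is the supremum of the capacities of its finite subsets. Capacity is increasing and subadditive. Let $\cE(f)=\sum_{e\in E}c(e)(f(e^+)-f(e^-))^2$. Dirichlet's principle states that, for finite $S$ and for $y\notin B$,
\begin{equation}\label{eq:dirichlet}
\begin{aligned}
\cpc(S)&=\inf\{\cE(f): f=1\text{ on }S\},\\
1/g_B(y,y)&=\inf\{\cE(f): f(y)=1,\ f=0\text{ on }B\},
\end{aligned}
\end{equation}
where $f$ ranges over finitely supported functions. If $D=V\setminus V_n$ and $S\subseteq V_n$, the effective conductance from $S$ to $D$ is the current that enters $D$ when $S$ is held at unit voltage:
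\begin{equation}\label{eq:current}
\cpc_D(S)=\sum_{x\in V_n}c(x,D)\,\bP_x(\tau_S<\tau_D).
\end{equation}
Here $c(x,D)$ is the total conductance of the edges from $x$ to $D$. As $n\to\infty$, $\cpc_D(S)$ decreases to $\cpc(S)$.

\begin{lem}\label{lem:tail}
If $\cpc(S)<\infty$, then $\inf\{\cpc(S\setminus W):W\text{ finite}\}=0$.
\end{lem}

\begin{proof}
Let $\delta>0$. Choose a finite $S_0\subseteq S$ with $\cpc(S_0)\geq\cpc(S)-\delta$, and a function $f$ with finite support $W$ such that $f=1$ on $S_0$ and $\cE(f)\leq\cpc(S)+\delta$. Given a finite $S_1\subseteq S\setminus W$, choose a finitely supported $f'$ with $f'=1$ on $S_0\cup S_1$ and $\cE(f')\leq\cpc(S)+\delta$. Then $f'-f=1$ on $S_1$ and $(f+f')/2=1$ on $S_0$, so that
\[
\cpc(S_1)\leq\cE(f'-f)=2\cE(f)+2\cE(f')-4\cE\big(\tfrac{f+f'}2\big)\leq8\delta.\qedhere
\]
\end{proof}

\medskip
\noindent\textbf{Forests wired at a set.}
For $B\subseteq V$, the oriented forest $F_B$ is generated by \defo{Wilson's algorithm} \cite{Wilson,BLPS} as follows. Begin with the vertices of $B$ and no edges. From each vertex of $V$ in turn, run an independent random walk until it hits the current forest, or forever if it never does, and add its loop-erasure, oriented in the direction of travel. The law of $F_B$ does not depend on the order of the vertices. Each vertex outside $B$ has one outgoing edge, and the vertices of $B$ have none.

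If $V\setminus B$ is finite, then $F_B$ is a spanning tree of the finite network $G/B$, in which $B$ is identified to a point. It is chosen with probability proportional to $w$ and oriented towards $B$. In general, put $B_n=B\cup(V\setminus V_n)$. Then the oriented forests $F_{B_n}$ converge weakly to $F_B$. This is proved in \cite[Theorem 5.1]{BLPS} for $B=\emptyset$, and the proof is the same for every $B$. The $\WUSF$ is $F_\emptyset$ with its orientation forgotten. Since every vertex of $F_\emptyset$ has out-degree one, its components are all one-ended if and only if its pasts are all finite.

The negative association theorem of Feder and Mihail \cite{FM} (see \cite[Theorem 4.4]{BLPS}) implies that, as sets of unoriented edges,
\begin{equation}\label{eq:domination}
F_{B'}\text{ is stochastically dominated by }F_B\text{ whenever }B\subseteq B'.
\end{equation}
Indeed, when $V\setminus B$ is finite, wiring a further vertex $x$ amounts to conditioning an auxiliary edge from $x$ to $B$ to be present rather than absent. The general case follows by taking limits.

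For $v\notin A$, let $T_v^A$ be the component of $v$ in $F_{A\cup\{v\}}$, which is also the past of $v$ in that forest. Thus $T_v=T_v^\emptyset$. By \eqref{eq:domination}, $T_v^A$ is stochastically decreasing in $A$, and by Wilson's algorithm $\P(x\in T_v^A)=\bP_x(\tau_v<\tau_A)$. For a finite subgraph $t$ we write $p^A(t)=\P(t\subseteq T_v^A)$, the vertex $v$ being understood. If $t$ is a tree that contains $v$ and avoids $A$, then
\begin{equation}\label{eq:det}
p^A(t)=w(t)\,\frac{\det g_A[t]}{g_A(v,v)}>0 .
\end{equation}
To see this, suppose first that $V\setminus A$ is finite, and let $Z(B)$ be the total weight of the spanning trees of $G/B$. The matrix-tree theorem and Jacobi's identity for complementary minors give $Z(A\cup S)/Z(A)=\det g_A[S]$ for $S\subseteq V\setminus A$, and $p^A(t)=w(t)Z(A\cup t)/Z(A\cup\{v\})$. The general case follows because $g_{A_n}\to g_A$. When $V\setminus A$ is finite we also have the \defo{spatial Markov property}: given $t\subseteq T_v^A$, the remaining edges of $F_{A\cup\{v\}}$ are distributed as $F_{A\cup t}$.

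For $A=\emptyset$, the next lemma is contained in \cite[Section 3]{LMS08}, where one implication is credited to \cite{JR08}.

\begin{lem}\label{lem:past}
Let $A\subseteq V$.
\begin{enumerate}
\item For $v\notin A$, the past of $v$ in $F_A$ is stochastically dominated by $T_v^A$.
\item All pasts in $F_A$ are finite almost surely if and only if $T_v^A$ is finite almost surely for every $v\notin A$.
\end{enumerate}
\end{lem}

\begin{proof}
Start Wilson's algorithm at $v$. Given the first loop-erased path $\eta$, the past of $v$ is distributed as $T_v^{A'}$ with $A'=(A\cup\eta)\setminus\{v\}\supseteq A$. This proves (1). It also proves the `if' part of (2), since the past of a vertex of $A$ consists of that vertex and the pasts of finitely many vertices outside $A$.

Conversely, suppose that $T=T_v^A$ is infinite with positive probability. Almost surely $T$ is not spanning: this is clear if $A\neq\emptyset$, and otherwise holds because $\inf_x\bP_x(\tau_v<\infty)=0$ by transience. Hence there is an oriented edge $e$ with
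\[
\delta=\P(T\text{ is infinite},\ e^-\in T,\ e^+\notin T)>0.
\]
Let $T_n=T_v^{A_n}$, fix $k$, and let $\mathcal A_n$ be the event that $T_n$ has at least $k$ vertices and contains $e^-$ but not $e^+$. Then
\[
\P(\mathcal A_n)=\P\big(\{\#T_n\geq k,\ e^-\in T_n\}\cup\{e^+\in T_n\}\big)-\P(e^+\in T_n).
\]
The first event on the right is open in the product topology, and $\P(e^+\in T_n)\leq\P(e^+\in T)$. So $\liminf_n\P(\mathcal A_n)\geq\delta$.

On $\mathcal A_n$, adding $e$ to $F_{A_n\cup\{v\}}$ gives a spanning tree of $G/A_n$ in which the past of $e^-$ is $T_n$. This operation is injective and multiplies weights by $c(e)$. Therefore the past of $e^-$ in $F_{A_n}$ has at least $k$ vertices with probability at least $c(e)g_{A_n}(v,v)\P(\mathcal A_n)$. This event depends on finitely many oriented edges. Letting $n\to\infty$ and then $k\to\infty$, we find that the past of $e^-$ in $F_A$ is infinite with probability at least $c(e)g_A(v,v)\delta>0$.
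\end{proof}

\section{Selecting a Path}\label{sec:selection}

Fix $A\subseteq V$ and $v\notin A$, and write $T=T_v^A$ and $p=p^A$. Let $\cP$ be the set of finite simple paths that start at $v$ and avoid $A$. Let $\Gamma\subseteq\cP$ be a finite family that is \defo{prefix-free}, meaning that no member is an initial segment of another. Trees containing $v$ are regarded as rooted at $v$.

\begin{defn}[Selection]
Let $t$ be a tree containing $v$ and at least one member of $\Gamma$, and let $t^*$ be the union of the members of $\Gamma$ contained in $t$. Start at $v$ and move repeatedly to a uniformly chosen child in $t^*$, stopping when there is none. Since $\Gamma$ is prefix-free, the path traced is a member of $\Gamma$. Let $s(\gamma,t)$ be the probability that it is $\gamma$. If $t$ contains no member of $\Gamma$, put $s(\,\cdot\,,t)=0$.
\end{defn}

For $\gamma\in\Gamma$ contained in $t$, the number $1/s(\gamma,t)$ is the product, over the non-terminal vertices of $\gamma$, of their numbers of children in $t^*$. Hence
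\begin{equation}\label{eq:monotone}
s(\gamma,t)\geq s(\gamma,t')\qquad\text{whenever }\gamma\subseteq t\subseteq t'.
\end{equation}
Let $q(\gamma)=\E[s(\gamma,T)]$, so that
\[
\sum_{\gamma\in\Gamma}q(\gamma)=\P(T\text{ contains a member of }\Gamma).
\]

\begin{prop}\label{prop:selection}
For every $\beta\in\cP$,
\begin{equation}\label{eq:selection}
\sum_{\gamma\in\Gamma}q(\gamma)\,\P(\beta\subseteq T\mid\gamma\subseteq T)\leq2\,\P(\beta\subseteq T).
\end{equation}
\end{prop}

\begin{proof}
All the quantities in \eqref{eq:selection} are determined by the law of finitely many edges. Replacing $A$ by $A_n$ and letting $n\to\infty$, we may therefore assume that $V\setminus A$ is finite.

Let $v=x_0,\ldots,x_m$ be the vertices of $\beta$. For $\gamma\in\Gamma$, let $k(\gamma)$ be the length of the longest common initial segment of $\gamma$ and $\beta$. For a tree $t\supseteq\beta$ and $0\leq k<m$, let $t^{(k)}$ be obtained from $t$ by removing $x_{k+1}$ and all its descendants, and let $t^{(m)}=t$. These trees increase with $k$, and every $\gamma\in\Gamma$ contained in $t$ is contained in $t^{(k(\gamma))}$. We begin with a deterministic estimate.

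\begin{lem}\label{lem:count}
For every tree $t\supseteq\beta$, we have $\sum_{\gamma\in\Gamma,\,\gamma\subseteq t}s(\gamma,t^{(k(\gamma))})\leq2$.
\end{lem}

\begin{proof}[Proof of lemma]
Let $k_1<\cdots<k_r$ be the values of $k(\gamma)$ for the members $\gamma$ of $\Gamma$ contained in $t$, and choose such a member $\gamma_j$ with $k(\gamma_j)=k_j$ for each $j$. Fix $j$. The terms with $k(\gamma)=k_j$ add up to at most the probability that the path selected in $t^{(k_j)}$ passes through $x_{k_j}$.

Let $i<j$. Both $\gamma_i$ and $\gamma_j$ are contained in $t^{(k_j)}$. The path $\gamma_j$ goes from $x_{k_i}$ to $x_{k_i+1}$. The path $\gamma_i$ cannot end at $x_{k_i}$, since it is not an initial segment of $\gamma_j$, and so it continues to a different child. Thus $x_{k_i}$ has at least two children in $(t^{(k_j)})^*$. This holds for each $i<j$, so the selected path reaches $x_{k_j}$ with probability at most $2^{1-j}$. Summing over $j$ proves the lemma.
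\end{proof}

Now fix $\gamma\in\Gamma$ such that $\gamma\cup\beta$ is a tree; the other members contribute nothing to \eqref{eq:selection}. For a set of edges $f$, let $\Phi(f)$ be the union of $\gamma$ with the components of $f$ that meet $\gamma$. This is an increasing function of $f$. By the spatial Markov property,
\begin{itemize}
\item given $\gamma\subseteq T$, the tree $T$ is distributed as $\Phi(F_{A\cup\gamma})$;
\item given $\gamma\cup\beta\subseteq T$, the tree $T^{(k(\gamma))}$ is distributed as $\Phi(F_{A\cup\gamma\cup\beta})$.
\end{itemize}
For the second statement, note that each component of $F_{A\cup\gamma\cup\beta}$ contains exactly one vertex of $A\cup\gamma\cup\beta$. Passing from $T$ to $T^{(k(\gamma))}$ removes precisely the part of $\beta$ outside $\gamma$ and the components attached to it.

By \eqref{eq:domination}, these two trees can be coupled so that the second is contained in the first. Both contain $\gamma$, so \eqref{eq:monotone} gives
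\[
\frac{q(\gamma)}{p(\gamma)}=\E\big[s(\gamma,T)\mid\gamma\subseteq T\big]\leq\E\big[s(\gamma,T^{(k(\gamma))})\mid\gamma\cup\beta\subseteq T\big].
\]
Multiplying by $p(\gamma\cup\beta)$ and summing over $\gamma$, we see that the left side of \eqref{eq:selection} is at most
\[
\E\Big[\sum_{\gamma\in\Gamma,\,\gamma\subseteq T}s(\gamma,T^{(k(\gamma))})\,;\ \beta\subseteq T\Big].
\]
By Lemma~\ref{lem:count}, this is at most $2\P(\beta\subseteq T)$.
\end{proof}

\subsection{The second moment method is sharp}
For a probability measure $\mu$ on $\Gamma$, define
\[
I^A(\mu)=\sum_{\gamma,\beta\in\Gamma}\mu(\gamma)\mu(\beta)\frac{p^A(\gamma\cup\beta)}{p^A(\gamma)\,p^A(\beta)}.
\]

\begin{corollary}\label{cor:energy}
If $\Gamma\subseteq\cP$ is finite, nonempty and prefix-free, then
\[
\frac1{\min_\mu I^A(\mu)}\leq\P(T_v^A\text{ contains a member of }\Gamma)\leq\frac2{\min_\mu I^A(\mu)}.
\]
\end{corollary}

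\begin{proof}
Call the probability $\pi$. The random variable $\sum_\gamma\mu(\gamma)\one(\gamma\subseteq T)/p(\gamma)$ has mean $1$ and second moment $I^A(\mu)$, so the lower bound follows from the Cauchy--Schwarz inequality. For the upper bound take $\mu=q/\pi$. By Proposition~\ref{prop:selection},
\[
I^A(\mu)=\frac1{\pi^2}\sum_{\beta\in\Gamma}\frac{q(\beta)}{p(\beta)}\sum_{\gamma\in\Gamma}q(\gamma)\P(\beta\subseteq T\mid\gamma\subseteq T)\leq\frac2{\pi^2}\sum_{\beta\in\Gamma}q(\beta)=\frac2\pi.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:criterion}]
Take $A=\emptyset$ and let $\Gamma$ be the family of simple paths of length $n$ from $v$. By \eqref{eq:det}, the kernel $p(\gamma\cup\beta)/(p(\gamma)p(\beta))$ is the kernel $\K$ of \eqref{eq:kernel}, so Corollary~\ref{cor:energy} gives the two bounds. Since $G$ is locally finite, $T_v$ is infinite if and only if it contains simple paths from $v$ of every length. The criterion now follows from Lemma~\ref{lem:past}(2).
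\end{proof}

\section{Proof of Theorem~\ref{thm:capacity} and its consequences}

\begin{proof}[Proof of Theorem~\ref{thm:capacity}]
Fix $k$. Let $\Gamma$ be the family of simple paths from $v$ of length at most $k$ that have capacity at least $\lambda$ and have no proper initial segment of capacity at least $\lambda$. It is finite and prefix-free. Take $n$ so large that $V_n$ contains $v$ and all these paths, and apply Proposition~\ref{prop:selection} with $A=D=V\setminus V_n$.

The tree $T=T_v^D$ contains at most one simple path from $v$ to any vertex $x\in V_n$. Summing \eqref{eq:selection} over the paths $\beta\in\cP$ that end at $x$ therefore gives
\[
\sum_{\gamma\in\Gamma}q(\gamma)\,\P(x\in T\mid\gamma\subseteq T)\leq2\,\P(x\in T).
\]
By the spatial Markov property and Wilson's algorithm, $\P(x\in T\mid\gamma\subseteq T)=\bP_x(\tau_\gamma<\tau_D)$ and $\P(x\in T)=\bP_x(\tau_v<\tau_D)$. Multiply by $c(x,D)$, sum over $x$, and use \eqref{eq:current} to obtain
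\[
\sum_{\gamma\in\Gamma}q(\gamma)\cpc_D(\gamma)\leq2\cpc_D(v).
\]
Since $\cpc_D(\gamma)\geq\cpc(\gamma)\geq\lambda$, the probability that $T_v^D$ contains a member of $\Gamma$ is at most $2\cpc_D(v)/\lambda$. Letting $n\to\infty$ and then $k\to\infty$ proves the stated bound for $T_v$, and Lemma~\ref{lem:past}(1) transfers it to the past of $v$.

Letting $\lambda\to\infty$, we see that almost surely, for every $v$, the finite simple paths from $v$ in the past of $v$ have bounded capacity. An infinite simple path in the past of $v$ differs in finitely many vertices from one that starts at $v$, and so has finite capacity. The last assertion follows because every infinite past contains an infinite simple path.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:uniform}]
By Lemma~\ref{lem:tail}, an infinite set of finite capacity contains vertices of arbitrarily small capacity. So in a uniformly transient network every infinite set has infinite capacity, and Theorem~\ref{thm:capacity} applies. Adding edges can only increase capacities, and hence preserves uniform transience.

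Now suppose that $G$ is transient and $\inf_v\cpc(v)=0$. We first choose vertices $y_0,y_1,\ldots$ and functions $u_0,u_1,\ldots$ with finite, pairwise disjoint supports such that $u_j(y_j)=1$ and $\cE(u_j)\leq4^{-j}$. Let $W$ be the union of the supports chosen before step $j$. For any $\delta>0$ there are a vertex $y_j$ and a finitely supported $u$ with $u(y_j)=1$ and $\cE(u)\leq\delta$. By \eqref{eq:dirichlet}, $u(x)^2\leq\delta g(x,x)$ for all $x$. If $\delta$ is small enough, then $u\leq1/2$ on $W$ and $u_j=\max(2u-1,0)$ has the required properties.

Form $G'$ by adding an edge of unit conductance from $y_{j-1}$ to $y_j$ for each $j\geq1$, and use primes for quantities defined in $G'$. For $k,N\geq1$, the function
\[
f=\sum_{j=k}^{k+N}\Big(1-\frac{j-k}N\Big)u_j
\]
equals $1$ at $y_k$ and vanishes on $Y_k=\{y_0,\ldots,y_{k-1}\}$. Its energy on the old edges is at most $(\sum_{j\geq k}2^{-j})^2=4^{1-k}$, and its energy on the new edges is $1+1/N$. By \eqref{eq:dirichlet}, $g'_{Y_k}(y_k,y_k)\geq(1+4^{1-k})^{-1}$. Using \eqref{eq:det} and expanding the determinant by successive Schur complements, the probability that $T'_{y_0}$ contains the first $n$ new edges is
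\[
\frac{\det g'[Y_{n+1}]}{g'(y_0,y_0)}=\prod_{k=1}^ng'_{Y_k}(y_k,y_k)\geq\prod_{k=1}^\infty\frac1{1+4^{1-k}}>0.
\]
Thus $T'_{y_0}$ is infinite with positive probability. By Lemma~\ref{lem:past}(2), the $\WUSF$ of $G'$ has, with positive probability, a component that is not one-ended.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:anchored}]
We claim that every finite connected set $S$ containing $o$ satisfies
\begin{equation}\label{eq:iso}
\frac1{\cpc(S)}\leq\frac4{f(|S|)}+16\int_{|S|}^\infty\frac{dt}{f(t)^2}.
\end{equation}
Estimates of this kind are well known (see \cite{LMS08} and \cite[Chapter 6]{LP}). We give the usual level-set proof to show that no regularity of $f$ is needed.

Let $S\subseteq V_n$, $D=V\setminus V_n$, $\varphi(x)=\bP_x(\tau_S<\tau_D)$ and $I=\cpc_D(S)$. For $0<t\leq1$ the set $W_t=\{\varphi\geq t\}$ lies between $S$ and $V_n$, and is connected by the maximum principle. Every edge of $\partial W_t$ carries current outwards, and the total is $I$. Suppose that $|W_t|\geq s$. Then $|\partial W_t|\geq f(s)$, while the edges of $\partial W_t$ across which $\varphi$ falls by more than $2I/f(s)$ have total conductance at most $f(s)/2$. Hence
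\[
\big|\{\varphi\geq t-2I/f(s)\}\big|\geq s+f(s)/2 .
\]
Put $s_0=|S|$ and $s_{k+1}=s_k+f(s_k)/2$. Since $s_k\to\infty$ and $V_n$ is finite, iterating from $t=1$ must eventually bring the level to zero or below. Therefore $1\leq2I\sum_k1/f(s_k)$.

If $f(s_{k+1})\leq2f(s_k)$, then $1/f(s_k)\leq8\int_{s_k}^{s_{k+1}}f(t)^{-2}\,dt$. The remaining terms $1/f(s_k)$ decrease at least geometrically, with ratio $1/2$, and so add up to at most $2/f(s_0)$. Letting $n\to\infty$ proves \eqref{eq:iso}.

It follows that $G$ is transient and that $\cpc(S)\to\infty$ as $|S|\to\infty$. Since $\inf_vc(v)>0$, every infinite connected set containing $o$ has infinite capacity. By subadditivity so does every infinite simple path, and Theorem~\ref{thm:capacity} applies.
\end{proof}

\section{Proof of Theorem~\ref{thm:wiring}}

Let $\eps>0$ be such that $\cpc(a)\geq\eps$ for all $a\in A$. A set of capacity at most $\eps/2$ is disjoint from $A$. We first show that wiring $A$ changes the probability of a path of such small capacity by at most a constant factor.

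\begin{lem}\label{lem:compare}
If $\gamma$ is a finite simple path from $v$ with $\cpc(\gamma)\leq\eps/2$, then $p^\emptyset(\gamma)\leq3\,p^A(\gamma)$.
\end{lem}

\begin{proof}
Let $S$ be the vertex set of $\gamma$, and put $M=g[S]$ and $N=g_A[S]$. Since $g_A(v,v)\leq g(v,v)$, it suffices by \eqref{eq:det} to show that $\det M\leq3\det N$. For $x\in S$ and $a\in A$, let
\begin{align*}
H(x,a)&=\bP_x(\tau_A<\infty,\ X_{\tau_A}=a),\\
J(x,a)&=c(x)\,\bP_x(\tau_A<\tau_S^+,\ X_{\tau_A}=a).
\end{align*}
The strong Markov property gives $M(x,y)-N(x,y)=\sum_aH(x,a)g(a,y)$. Decomposing according to the last visit to $S$ before $\tau_A$ gives $H=NJ$. Since $g(a,x)\leq g(a,a)\leq1/\eps$ for $a\in A$, it follows that
\[
\operatorname{tr}\big(N^{-1}(M-N)\big)=\sum_{x\in S}\sum_{a\in A}J(x,a)g(a,x)\leq\frac1\eps\sum_{x\in S}\sum_{a\in A}J(x,a).
\]
Another last-exit decomposition shows that, for $a\in A$,
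\[
\bP_a(\tau_S<\infty)=\sum_{x\in S}g(a,x)\,c(x)\bP_x(\tau_S^+=\infty)\leq\frac{\cpc(S)}\eps\leq\frac12.
\]
Consequently
\[
\frac\eps2\geq\cpc(S)\geq\sum_{x\in S}\sum_{a\in A}J(x,a)\,\bP_a(\tau_S=\infty)\geq\frac12\sum_{x\in S}\sum_{a\in A}J(x,a),
\]
and the trace above is at most $1$. The eigenvalues $\lambda_i$ of $N^{-1}M$ are positive, since $M$ and $N$ are positive definite. Thus $\det M/\det N=\prod_i\lambda_i\leq\exp\sum_i(\lambda_i-1)\leq\exp(1)<3$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:wiring}]
If all components of the $\WUSF$ are one-ended almost surely, then every $T_v$ is finite almost surely by Lemma~\ref{lem:past}(2). So is every $T_v^A$, by \eqref{eq:domination}, and hence so is every past in $F_A$.

Conversely, suppose that $F_\emptyset$ has an infinite past with positive probability. By Theorem~\ref{thm:capacity}, every infinite directed path leading into a vertex has finite capacity. By Lemma~\ref{lem:tail}, its capacity is at most $\eps/2$ once a finite segment is removed. Hence there are a vertex $v$ and a number $\pi>0$ such that, with probability $\pi$, the past of $v$ contains an infinite simple path from $v$ of capacity at most $\eps/2$. In particular $v\notin A$.

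Let $\Gamma_n$ be the family of simple paths of length $n$ from $v$ with capacity at most $\eps/2$. These paths avoid $A$. By Lemma~\ref{lem:past}(1), $T_v$ contains a member of $\Gamma_n$ with probability at least $\pi$. Corollary~\ref{cor:energy} therefore provides a probability measure $\mu$ on $\Gamma_n$ with $I^\emptyset(\mu)\leq2/\pi$. Now $p^A(\gamma\cup\beta)\leq p^\emptyset(\gamma\cup\beta)$ by \eqref{eq:domination}, so Lemma~\ref{lem:compare} gives
\[
I^A(\mu)\leq9\,I^\emptyset(\mu)\leq18/\pi.
\]
By Corollary~\ref{cor:energy} again, $T_v^A$ contains a member of $\Gamma_n$ with probability at least $\pi/18$. This holds for every $n$, so $T_v^A$ is infinite with positive probability. By Lemma~\ref{lem:past}(2), $F_A$ has an infinite past with positive probability.

Finally, the expected number of vertices of $T_v^A$ is
\[
\sum_{x\in V}\bP_x(\tau_v<\tau_A)=\frac1{g_A(v,v)}\sum_{x\in V}g_A(v,x)=\frac1{g_A(v,v)}\,\bE_v\Big[\sum_{0\leq n<\tau_A}\frac1{c(X_n)}\Big].
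\]
So \eqref{eq:finitetime} implies that every $T_v^A$, and hence every past in $F_A$, is finite almost surely.
\end{proof}

\section{Stationary random networks and the proof of Theorem~\ref{thm:stationary}}

We work on the space of isomorphism classes of rooted networks, with the Borel structure described in \cite{AL07}. For a nonnegative Borel function $f$ on this space, let $Pf(G,\rho)=\bE_\rho[f(G,X_1)]$. A measure $m$ on the space, not necessarily finite, is \defo{excessive} if $\int Pf\,dm\leq\int f\,dm$ for all such $f$.

The law of a stationary random rooted network is excessive, with equality. A random rooted network is \defo{reversible} if $(G,\rho,X_1)$ and $(G,X_1,\rho)$ have the same law, which implies stationarity but is strictly stronger \cite{BC12}. If $\nu$ is the law of a unimodular random rooted network, the mass-transport principle shows that $dm=c(\rho)\,d\nu$ is excessive, and $\int c(\rho)^{-1}\,dm=1$. The following theorem therefore contains both Theorem~\ref{thm:stationary} and \cite[Theorem 2.4]{H18}.

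\begin{thm}\label{thm:excessive}
Let $m$ be an excessive measure, carried by transient networks, with $\int c(\rho)^{-1}\,dm<\infty$. Then for $m$-almost every $(G,\rho)$, almost surely all components of the $\WUSF$ of $G$ are one-ended.
\end{thm}

\begin{proof}
Fix a rational $\eps>0$. In each network let $A=\{x:\cpc(x)\geq\eps\}$, and let $\chi(G,\rho)=\one(\rho\in A)$. Put $Qf=P((1-\chi)f)$. Since $m$ is excessive, every nonnegative $f$ satisfies
\[
\int f\,dm=\int\chi f\,dm+\int(1-\chi)f\,dm\geq\int\chi f\,dm+\int Qf\,dm.
\]
Iterating gives $\int f\,dm\geq\int\chi\sum_{n\geq0}Q^nf\,dm$. Take $f(G,\rho)=1/c(\rho)$. Then $\sum_{n\geq0}Q^nf$ is the function
\[
\psi(G,\rho)=\bE_\rho\Big[\sum_{0\leq n<\tau_A^+}\frac1{c(X_n)}\Big],
\]
and so the set $\mathcal N=\{\chi=1,\ \psi=\infty\}$ is $m$-null. Moreover $\int P^n\one_{\mathcal N}\,dm\leq m(\mathcal N)=0$ for every $n$, and the walk can reach every vertex. Thus, for $m$-almost every $(G,\rho)$, we have $\psi(G,a)<\infty$ for all $a\in A$, simultaneously for all rational $\eps>0$.

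Fix such a transient network, and choose a rational $\eps$ with $0<\eps\leq\cpc(\rho)$, so that $A$ is nonempty. Given $v\notin A$, take a shortest path from $A$ to $v$, starting at $a\in A$ say. With positive probability the walk from $a$ follows this path, and so reaches $v$ before time $\tau_A^+$. Since $\psi(G,a)<\infty$, the Markov property shows that $\psi(G,v)<\infty$. This is \eqref{eq:finitetime}, and Theorem~\ref{thm:wiring} completes the proof.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:graphs}]
Transience does not depend on the root, so conditioning on transience or on recurrence preserves stationarity. The transient case is Theorem~\ref{thm:stationary}, since $c(\rho)\geq1$.

Suppose that $G$ is recurrent. We claim that $(G,\rho)$ is then reversible; for bounded degrees this follows from \cite{BC12}. Let $f$ be a bounded Borel function of doubly-rooted graphs, and let $f^*(G,x,y)=f(G,y,x)$. By the ergodic theorem, the averages
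\[
L_n(f)=\frac1n\sum_{k=0}^{n-1}f(G,X_k,X_{k+1})
\]
converge almost surely to a limit with mean $\E[f(G,\rho,X_1)]$. Let $\sigma_j$ be the time of the $j$th return to $\rho$. Given $(G,\rho)$, the loop $(X_0,\ldots,X_{\sigma_j})$ has the same law as its time-reversal, so that $\E[L_{\sigma_j}(f)]=\E[L_{\sigma_j}(f^*)]$. Letting $j\to\infty$ gives $\E[f(G,\rho,X_1)]=\E[f(G,X_1,\rho)]$, as claimed.

Biasing a reversible random graph by $1/\deg(\rho)$ gives an equivalent law that is unimodular \cite{AL07,BC12}. By \cite[Theorem 1]{vEH}, the uniform spanning tree of a recurrent unimodular random rooted graph almost surely has the same number of ends as the graph.
\end{proof}

We finish with a variant of the counterexample in \cite{H16}.

\begin{example}[The moment condition is optimal]\label{ex:moment}
Let $\phi:(0,\infty)\to[0,\infty)$ be a Borel function with $x\phi(x)\to0$ as $x\to0$. Choose a decreasing sequence $0<a_n\leq2^{-n}$ such that $x\phi(x)\leq2^{-n}$ whenever $x\leq2a_n$. Take the $3$-regular tree with unit conductances, and attach to each of its vertices a half-line whose $n$th edge has conductance $a_n$. The resulting network $G$ is transient.

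Let $o_0,o_1,\ldots$ be the vertices of one of the half-lines, starting from its base, and let $\rho=o_n$ with probability proportional to $c(o_n)$. As in \cite{H16}, $(G,\rho)$ is reversible. Since $c(o_n)\leq2a_n$ for $n\geq1$, we have $\E[\phi(c(\rho))]<\infty$. But a walk started on a half-line hits its base almost surely, so by Wilson's algorithm each half-line lies in the past of its base. No component of the $\WUSF$ is one-ended.
\end{example}

\begin{thebibliography}{99}
\footnotesize

\bibitem{AL07} D.~Aldous and R.~Lyons, Processes on unimodular random networks, \emph{Electron. J. Probab.} \textbf{12} (2007), 1454--1508.

\bibitem{BC12} I.~Benjamini and N.~Curien, Ergodic theory on stationary random graphs, \emph{Electron. J. Probab.} \textbf{17} (2012), no.~93.

\bibitem{BLPS} I.~Benjamini, R.~Lyons, Y.~Peres and O.~Schramm, Uniform spanning forests, \emph{Ann. Probab.} \textbf{29} (2001), 1--65.

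\bibitem{BPP} I.~Benjamini, R.~Pemantle and Y.~Peres, Martin capacity for Markov chains, \emph{Ann. Probab.} \textbf{23} (1995), 1332--1346.

\bibitem{vEH} D.~van Engelenburg and T.~Hutchcroft, The number of ends in the uniform spanning tree for recurrent unimodular random graphs, arXiv:2301.03875.

\bibitem{FM} T.~Feder and M.~Mihail, Balanced matroids, \emph{Proc. 24th ACM Symposium on Theory of Computing} (1992), 26--38.

\bibitem{H16} T.~Hutchcroft, Wired cycle-breaking dynamics for uniform spanning forests, \emph{Ann. Probab.} \textbf{44} (2016), 3879--3892.

\bibitem{H18} T.~Hutchcroft, Interlacements and the wired uniform spanning forest, \emph{Ann. Probab.} \textbf{46} (2018), 1170--1200.

\bibitem{JR08} A.~A.~J\'arai and F.~Redig, Infinite volume limit of the Abelian sandpile model in dimensions $d\geq3$, \emph{Probab. Theory Related Fields} \textbf{141} (2008), 181--212.

\bibitem{JW14} A.~A.~J\'arai and N.~Werning, Minimal configurations and sandpile measures, \emph{J. Theoret. Probab.} \textbf{27} (2014), 153--167.

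\bibitem{LY26} X.~Li and Y.~Yu, A zero--one law for swap-invariant events in uniform spanning forests, arXiv:2610.00938.

\bibitem{Lyons92} R.~Lyons, Random walks, capacity and percolation on trees, \emph{Ann. Probab.} \textbf{20} (1992), 2043--2088.

\bibitem{LMS08} R.~Lyons, B.~J.~Morris and O.~Schramm, Ends in uniform spanning forests, \emph{Electron. J. Probab.} \textbf{13} (2008), 1702--1725.

\bibitem{LP} R.~Lyons and Y.~Peres, \emph{Probability on Trees and Networks}, Cambridge University Press, 2016.

\bibitem{Morris} B.~Morris, The components of the wired spanning forest are recurrent, \emph{Probab. Theory Related Fields} \textbf{125} (2003), 259--265.

\bibitem{Pem91} R.~Pemantle, Choosing a spanning tree for the integer lattice uniformly, \emph{Ann. Probab.} \textbf{19} (1991), 1559--1574.

\bibitem{Tho92} C.~Thomassen, Isoperimetric inequalities and transient random walks on graphs, \emph{Ann. Probab.} \textbf{20} (1992), 1592--1600.

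\bibitem{Wilson} D.~B.~Wilson, Generating random spanning trees more quickly than the cover time, \emph{Proc. 28th ACM Symposium on Theory of Computing} (1996), 296--303.

\end{thebibliography}

\end{document}
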